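\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}
\title{Semistable reduction up to Frobenius over a base of any dimension}
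\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the semistable reduction conjecture of Abramovich and Karu in characteristic $p$, up to Frobenius. After an alteration of the base and a birational modification of the total space, any projective family of varieties has, \'etale locally, the same perfection as a semistable family. There is no restriction on $p$ or on the dimensions of the base and the fibers. In particular, up to Frobenius, polystable birational models exist over every valuation ring of characteristic $p$ with algebraically closed fraction field. The main step shows that wild quotients of suitable towers of curves become toroidal on perfections after a toroidal modification.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

\subsection{Statement of result}
We work over an algebraically closed field $k$ of characteristic $p>0$. Varieties are integral, alterations are projective, and points are closed unless we say otherwise. We write $A^{\perf}$ for the colimit of a ring $A$ along Frobenius, and $\cO^h$ for a henselized local ring.

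Let $S$ be a smooth variety with a strict normal crossings divisor $D$, and let $t_1,\dots,t_r$ define the components of $D$ through a point $s$. A \emph{standard semistable scheme} at $s$ is a scheme
$$W=\Spec\ \cO_{S,s}[x_{ij},\,y_1,\dots,y_l,\,z_1,\dots,z_m]\Big/\Big(t_i-\prod_j x_{ij}\ :\ 1\le i\le r\Big),$$
with the boundary $\prod x_{ij}\prod y_j=0$.

\begin{definition}
Let $X$ be a variety over $S$ and $Z\subset X$ a closed subset. We say that $(X,Z)\to(S,D)$ is \emph{semistable up to Frobenius} if for each $x\in X$, with image $s$, there are a standard semistable scheme $W$ at $s$, a point $w\in W$ over $s$, and an isomorphism of $\cO_{S,s}$-algebras
$$(\cO^h_{W,w})^{\perf}\ \simeq\ (\cO^h_{X,x})^{\perf}$$
which matches the boundary of $W$ with $Z$.
\end{definition}

Such an isomorphism spreads out to \'etale neighborhoods. So $X$ has, \'etale locally, a finite radicial cover which is smooth, and which is semistable in the usual sense over a Frobenius cover of $S$.

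\begin{theorem}\label{Th:main}
Let $X\to S$ be a surjective morphism of projective varieties with geometrically irreducible generic fiber, and let $Z\subsetneq X$ be closed. Then there are
\begin{enumerate}
\item an alteration $S'\to S$ with $S'$ smooth, and a strict normal crossings divisor $D'\subset S'$,
\item a normal projective variety $X'$ with a birational morphism to the reduced main component of $X\times_SS'$, and a closed subset $Z'\subset X'$ containing the preimage of $Z$,
\end{enumerate}
such that $(X',Z')\to(S',D')$ is semistable up to Frobenius.
\end{theorem}

Allowing bases of all dimensions gives access to non-noetherian bases.

\begin{corollary}\label{Cor:valuation}
Let $\cO$ be a valuation ring of characteristic $p$, of any rank, with algebraically closed fraction field. Let $\cX$ be an integral flat projective $\cO$-scheme. There is a projective birational morphism $\cX'\to\cX$ such that the perfection of $\cX'$ is \'etale locally isomorphic to the perfection of a polystable scheme
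$$\Spec\ \cO[x_{ij},z_1,\dots,z_m]\Big/\Big(a_i-\prod_jx_{ij}\Big),\qquad 0\neq a_i\in\cO.$$
\end{corollary}

\subsection{Semistable reduction, alterations, and inseparability}
In characteristic $0$, semistable reduction over a curve goes back to \cite{KKMS}. Abramovich and Karu \cite{AK} proved a weak form over an arbitrary base and reduced the full statement to a combinatorial conjecture, which Adiprasito, Liu and Temkin proved in \cite{ALT}. Abramovich, Temkin and W\l odarczyk developed resolution in families in \cite{ATW-relative}. In the introduction to \cite{ATW-weighted} they name families and positive characteristic as two directions for their weighted methods. Here we treat the two together.

In characteristic $p$, de Jong \cite{dJ1,dJ2} dominates any family by a tower of nodal curves, at the cost of an alteration of the \emph{total space}. Abramovich and Oort \cite{AO} asked whether the alteration needed to desingularize a variety can be taken purely inseparable. Temkin \cite{Temkin} proved this locally along a valuation, on a model depending on the valuation. Perry and Schreieder \cite{PS} report resolution when $p$ is large compared with the dimension.

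Theorem \ref{Th:main} removes the separable part of de Jong's alteration of the total space. It does so on a single projective model, in families, and for every $p$. The alteration of the base cannot be removed, as is already seen for families of curves.

\subsection{What is not proved}
The theorem falls short of semistable reduction itself in two ways. First, $X'$ may be singular. Its local smooth covers need not glue, so we do not answer the question of Abramovich and Oort. Second, as in \cite{AK}, the generic fiber is modified even when it is smooth.

\subsection{Tools and methods}
Following de Jong, we write $X$, birationally and up to Frobenius, as the quotient of a tower of stable curves $Y$ by a finite group $G$. In characteristic $0$ such a quotient can be made toroidal \cite{AdJ}. Our task is to do so when $p$ divides the orders of the stabilizers.

Locally the tower provides coordinates $x_1,\dots,x_n$, one for each curve. We measure the action of a wild element $g$ by its \emph{displacements} $gx_i/x_i-1$. These generate the logarithmic fixed ideal familiar from \cite{KS}; see \cite{KL} for the relation between fixed ideals and regularity of quotients. The proof has three steps.

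In Section \ref{Sec:curves} we add marked points to the curves until the vanishing loci of the displacements are unions of strata. New marked points create new fixed points. We end this regress by closing a set of polynomials under Hasse derivatives, in the spirit of Thom's lemma and of Ax \cite{Ax}.

In Section \ref{Sec:good} we use the fact that replacing $x_i$ by $x_i^{1/Q^{n-i}}$, for a power $Q$ of $p$, respects the group action. These exponents serve as weights. After a toroidal modification they can be chosen at each point so that every wild element moves one coordinate far more than the others. The use of Frobenius to weaken wild ramification is also central to \cite{Temkin}.

In Section \ref{Sec:quotient} we produce toric coordinates on the quotient, by taking norms in the dominant direction and Lagrange interpolation in the others. Section \ref{Sec:semistable} then concludes using \cite{ALT}. No resolution theorem in positive characteristic is used, apart from toric resolution and de Jong's theorem.

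\subsection{An example}\label{Sec:example}
Let the additive group $\FF_q$ act on $\PP^1\times\PP^1$ by $(a_1,a_2)\mapsto(a_1+c,a_2+c)$, and put $x_i=1/a_i$. Near the fixed point $x_1=x_2=0$, the displacement of $x_i$ by $c\ne0$ is a unit times $x_i$. If $Q>1$ is a power of $q$, the functions
$$\eta_1=(a_1^q-a_1)^{-1/q}=\frac{x_1}{1-x_1^{1-1/q}},\qquad
\eta_2=(a_2-a_1^{1/Q})^{-1}=\frac{x_2}{1-x_2/x_1^{1/Q}}$$
are invariant. Blow up the fixed point. At the points of the exceptional curve where $x_1$ divides $x_2$, the ratios $\eta_i/x_i$ are units, and $\eta_1,\eta_2/\eta_1$ are coordinates on the perfection of the quotient. At the remaining point no such $Q$ works, and one exchanges $x_1$ and $x_2$. So the coordinates depend on the point.

\tableofcontents

\section{Toroidal families and flagged actions}

\subsection{Charts}
Let $S$ be smooth and projective with a strict normal crossings divisor $D$. Let $Y\to S$ be a surjective morphism of projective varieties with geometrically integral generic fiber of dimension $n$. Let $U\subset Y$ be a dense open, called the \emph{interior}. For $y\in Y$ over $s\in S$ we write $R=\cO^h_{Y,y}$, and we let $t_1,\dots,t_r$ be as above.

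A \emph{chart} at $y$ is a tuple $x_1,\dots,x_n$ of rational functions on $\Spec R$, together with a strictly convex rational cone $\sigma\subset\RR_{\ge0}^r\times\RR^n$, which identifies $R$ with the henselization of
$$V_\sigma=\Spec\ \cO_{S,s}\big[\,t^ax^b\ :\ (a,b)\in\sigma^\vee\cap\ZZ^{r+n}\,\big]$$
at a point over $s$ where all $t^ax^b$ with $(a,b)\notin\sigma^\perp$ vanish. We require $U$ to correspond to the locus where all $t^ax^b$ are invertible. If every point has a chart, we call $Y\to S$ a \emph{toroidal family}.

The scheme $V_\sigma$ is essentially smooth over a toric variety, so the language of toroidal embeddings \cite{KKMS} applies. In particular $R$ is a normal domain, with fraction field $F$. A \emph{monomial} is an element of $F$ invertible over $U$, or equivalently a unit of $R$ times some $t^ax^b$.

The prime ideals of the monoid of monomials in $R$ generate the prime ideals of the closures of the strata of $\Spec R$. These closures are again toroidal. So a function on one of them, with no zero on its open stratum, is the restriction of a monomial. We write $\fn$ for the ideal generated by all non-unit monomials in $R$. It defines the stratum through $y$.

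\subsection{Refinements}\label{Sec:refinements}
A \emph{toroidal modification} is a composition of normalized blowings up of fractional ideals that are locally generated by monomials. A \emph{refinement} of $Y\to S$ is a family $Y'\to S'$ obtained as follows. Take an alteration $S'\to S$ with $S'$ smooth, and a strict normal crossings divisor $D'$ containing the preimage of $D$. Normalize the main component of $Y\times_SS'$, and apply a toroidal modification. When a group acts on $Y$ over $S$, we take the modification to be equivariant.

A refinement is a toroidal family. If $y'$ lies over $y$, a chart $x_1,\dots,x_n$ at $y$ is also a chart at $y'$, for a cone $\sigma'\subset\RR_{\ge0}^{r'}\times\RR^n$ mapping to $\sigma$. The local homomorphism $R\to R'$ is injective and carries $\fn$ into $\fn'$.

\subsection{Flagged actions}
Let a finite group $G$ act faithfully on a toroidal family $Y$ over $S$, preserving $U$. Consider the following condition on the stabilizer $G_y$.
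\begin{enumerate}
\item[(F1)] For every monomial $m$ and every $g\in G_y$ we have $gm/m\in k^\times(1+\fn)$.
\end{enumerate}
Given (F1) and a chart, the residues of $gx_i/x_i$ define a homomorphism
$$\chi=(\chi_1,\dots,\chi_n)\colon G_y\to(k^\times)^n.$$
Let $P_y$ be its kernel and $A_y$ its image. For $g\in P_y$ the \emph{displacements} are
$$u_{g,i}=gx_i/x_i-1\ \in\ \fn.$$

\begin{definition}
The action is \emph{flagged} if every point satisfies (F1) and has a chart such that for all $i$:
\begin{enumerate}
\item[(F2)] for $g\in G_y$, the element $gx_i$ is separable algebraic over $k(S)(x_1,\dots,x_i)$;
\item[(F3)] for $g\in P_y$, the zero set of $(u_{g,1},\dots,u_{g,i})$ is a union of strata of $\Spec R$.
\end{enumerate}
\end{definition}

A flagged action remains flagged on restriction to a subgroup.

\begin{lemma}\label{Lem:flagged}
\begin{enumerate}
\item Condition {\rm(F1)} holds as soon as it holds for the monomials $x_i$ of a chart. In that case $G_y$ acts trivially on $R/\fn$.
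\item Assume {\rm(F1)}. If $g\in G_y$ has order prime to $p$, there is a chart $x_i'\in x_i(1+\fn)$ with $gx_i'=\chi_i(g)x_i'$. The group $P_y$ is the unique Sylow $p$-subgroup of $G_y$.
\item If {\rm(F1)} holds everywhere, then the fixed locus of each $g\in G$ is a union of strata, and {\rm(F3)} holds for $i=n$ in any chart.
\item A refinement of a flagged action is flagged.
\end{enumerate}
\end{lemma}

\begin{proof}
We use that a local homomorphism out of $R$, to a henselian local ring, is determined by its restriction to the coordinate ring of $V_\sigma$.

(1) If $t^ax^b$ is a unit then $\chi(g)^b=1$, because $g$ acts trivially on the residue field. So $g$ acts trivially on $R/\fn$, and (F1) holds for units as well as for the $t^ax^b$.

(2) If $g$ has order $\ell$, put $x_i'=\ell^{-1}\sum_{j=1}^\ell\chi_i(g)^{-j}g^jx_i$. The substitution $x_i\mapsto x_i'$ defines an endomorphism of $R$ which is the identity on the $\fn$-adic graded ring. It is therefore an automorphism, and the $x_i'$ form a chart. If moreover $g\in P_y$, then $g$ fixes this chart and $g=1$. So $P_y$ is a $p$-group, while $A_y$ has order prime to $p$.

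(3) The first assertion follows from (1). Let $g\in P_y$ and let $\fq\subset R$ be a prime. If $\fq$ contains all $u_{g,i}$, then $g$ is the identity modulo $\fq$. Conversely, if $g$ is the identity modulo $\fq$, then $gx_i/x_i$ is a $p$-power root of unity in the domain $R/\fq$, hence equals $1$ there. So the $u_{g,i}$ cut out the fixed locus.

(4) Use the same charts. Condition (F1) persists by (1), condition (F2) is unchanged, and preimages of strata are unions of strata.
\end{proof}

\section{Towers of stable curves}\label{Sec:curves}

\subsection{Prepared curves}
Let a finite group $G$ act on a stable pointed curve $\cC\to B$ and on its base, permuting the marked sections.

\begin{definition}
The curve is \emph{prepared} if for all $b\in B$ and $g\in G_b$:
\begin{enumerate}
\item[(P1)] $g$ does not exchange the two branches at any node of $\cC_b$;
\item[(P2)] if $g$ fixes a smooth unmarked point of $\cC_b$, it is the identity on the component through that point.
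\end{enumerate}
\end{definition}

These conditions concern only the fibers. They survive any base change $B'\to B$ which is equivariant for a homomorphism $G'\to G$.

\begin{lemma}\label{Lem:curve-step}
Let $\bar G$ have a flagged action on $Y\to S$, and let $\cC\to Y$ be a stable pointed curve, smooth over the interior. Let $G$ act faithfully on $\cC$, compatibly with a homomorphism $G\to\bar G$, and assume the curve is prepared. Then $\cC\to S$ is a toroidal family, whose boundary consists of the marked sections and the preimage of the boundary of $Y$, and the action of $G$ is flagged.
\end{lemma}

\begin{proof}
Let $y\in\cC$ lie over $b$, and let $x_1,\dots,x_{n-1}$ be a chart at $b$ satisfying (F2) and (F3). We extend it to a chart at $y$ as follows.
\begin{itemize}
\item If $y$ is a node, it has an equation $x_nx_n'=m$. Here $m$ is a monomial at $b$, since the curve is smooth over the interior.
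\item If $y$ is marked, let $x_n$ define the marked section.
\item Otherwise let $x_n-1$ restrict to a local parameter on the fiber.
\end{itemize}

Let $g\in G_y$. By Lemma \ref{Lem:flagged} it fixes the stratum $T$ through $b$ pointwise. In the first two cases $gx_n/x_n$ is a unit, by (P1) in the case of a node. Moreover $R/\fn=\cO^h_{T,b}$, on which $g$ acts trivially. So the image of $gx_n/x_n$ in $R/\fn$ is a root of unity, and (F1) holds.

In the third case $g$ is the identity on the component of $\cC_b$ through $y$, by (P2). All nodes of $\cC_b$ persist over $\cO^h_{T,b}$. Normalizing along them gives a disjoint union of smooth stable pointed curves over this ring. Their automorphism schemes are unramified, so $g$ is the identity on the one containing $y$. Hence $g$ acts trivially on $R/\fn$, and (F1) holds again.

Conditions (F2) and (F3) for $i<n$ pull back from $b$. For $i=n$, condition (F2) is automatic and (F3) is Lemma \ref{Lem:flagged}(3).
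\end{proof}

\subsection{Preparing a curve}
We need a fact about discs. Let $\Omega$ be a complete algebraically closed non-archimedean field of characteristic $p$.

\begin{lemma}\label{Lem:disc}
Let $\mathbb D$ be a closed unit disc over $\Omega$.
\begin{enumerate}
\item A finite group of automorphisms of $\mathbb D$ acting freely on $\mathbb D(\Omega)$ is a $p$-group.
\item If a nonzero polynomial $h$ has a zero in $\mathbb D$, then for some nonzero Hasse derivative $h^{[j]}$, $j\ge0$, the number of zeros in $\mathbb D$, with multiplicities, is a power of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g$ have prime order $\ell\ne p$. After a translation, $g$ acts on the reduction of the coordinate $w$ by a root of unity $\zeta$. Then $\ell^{-1}\sum_{j=1}^\ell\zeta^{-j}g^jw$ is again a coordinate, and $g$ fixes its zero.

(2) Choose a nonzero Hasse derivative $f$ of $h$ with the least positive number $m$ of zeros in $\mathbb D$. After scaling, $f$ has integral coefficients and its reduction has degree $m$. Let $p^e$ be the largest power of $p$ dividing $m$. Since $\binom m{p^e}\ne0$ in $\FF_p$, the polynomial $f^{[p^e]}$ is nonzero and has $m-p^e$ zeros in $\mathbb D$. It is a scalar multiple of a Hasse derivative of $h$, so $m=p^e$.
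\end{proof}

All composita below are formed in a fixed algebraic closure.

\begin{proposition}\label{Prop:prepare}
Let $E/k$ be finitely generated, let $K/E(z)$ be a finite normal extension, and let $f_1,\dots,f_m\in K^\times$. There are a finite normal extension $E'/E$, a normal projective model $B$ of $E'$, and a generically smooth stable pointed curve $\cC\to B$ with function field $KE'$, such that $G=\Aut(KE'/E(z))$ acts on $\cC\to B$, the curve is prepared, and the zeros and poles of the $f_j$ on the generic fiber are marked.
\end{proposition}

\begin{proof}
For $E'$ large, $KE'$ is the function field of a smooth projective geometrically connected curve $C$ over $E'$. Put $\Gamma=\Aut(KE'/E'(z))$, so that $z\colon C/\Gamma\to\PP^1_{E'}$ is purely inseparable. Choose a finite set $\Delta_0$ of points of $\PP^1_E$ containing $0,1,\infty$, the images of the zeros and poles of the $f_j$, and the images of the geometric points with nontrivial stabilizer in $\Gamma$.

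For any finite $\Delta\supset\Delta_0$, mark $C$ by $z^{-1}(\Delta)$. After enlarging $E'$, the marked points are rational and the pointed curve has a stable model over a normal projective model $B$ of $E'$; see \cite[2.24]{dJ1}. Replacing $B$ by the normalized join of its conjugates, we may assume that $G$ acts on $B$. The action extends to the stable model, because Isom schemes of stable pointed curves are finite and $B$ is normal.

We enlarge $\Delta$ three times, enlarging $E'$, $B$ and $G$ with it. Each new model has an equivariant contraction to the pullbacks of the earlier ones, and the fibers of a contraction are points or trees of smooth rational curves. The tree over a node contains a unique \emph{chain} of components joining the two branches. The tree over a marked point contains a unique chain joining the rest of the curve to that marking.

We will use the following remark twice. Suppose a function $h$ defines a relative effective Cartier divisor on an open subset of an earlier model, and its zeros on $C$ are marked in the new model. Then every point of the pulled back divisor lies on the image of a marked section, since by flatness each of its components dominates the base.

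To study a fiber over $b\in B$, we choose a rank one valuation of $E'$ centered at $b$, and let $\Omega$ be the completed algebraic closure. The preimage in $C_\Omega^{\rm an}$ of a smooth point of the fiber is an open disc, and that of a node is an open annulus.

\emph{Step 1: nodes.} Let $\cC_0$ be the model for $\Delta_0$, and let $c$ be a node with equation $xx'=m$. Choose $h\in\cO_{\cC_0,c}$ in the ideal of the relative singular scheme, with a simple zero on each branch. Then $h=\alpha x+\beta x'$ with $\alpha,\beta$ units, and the same holds at nearby nodes. Finitely many such functions serve all nodes. Add the images of their zeros on $C$ to $\Delta_0$, obtaining $\Delta_1$.

We claim that the model $\cC$ for any $\Delta\supset\Delta_1$ satisfies (P1). Let $c$ be a node of the fiber of $\cC_0$ at $b$. By the remark, some marked section of $\cC$ passes through $c$ and has $x/x'$ restricting to a unit on it. This property of a section is independent of the coordinates and symmetric in $x,x'$. All such sections leave the chain over $c$ at the same component, the one corresponding to the radius $|x|=|m|^{1/2}$. So this component is preserved by every $g$ that fixes $c$.

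Suppose now that $g$ exchanges the branches at a node $e$ of $\cC_b$. If $e$ is one of the nodes along the chain over a node of $\cC_0$, then $g$ reverses that chain about $e$ and preserves none of its components, a contradiction. Otherwise $e$ separates $\cC_b$ into two parts, exactly one of which is contracted in $\cC_0$, and these cannot be exchanged. The claim follows.

\emph{Step 2: isolated fixed points.} Let $\cC_1$ be the model for $\Delta_1$. For each $g$, take the locus in the smooth part of $\cC_1$ where the fixed scheme of $g$ is quasi-finite over the base. Near each of its points, this locus lies in a relative effective Cartier divisor: take a function in its ideal which is nonzero on the fiber. Finitely many such divisors cover all these loci. Add the images of their generic fibers to $\Delta_1$, obtaining $\Delta_2$.

\emph{Step 3: derivatives.} Let $0\ne h\in E[z]$ vanish on $\Delta_2\smallsetminus\{\infty\}$. Let $\Delta$ consist of $\infty$ and the zeros of all nonzero Hasse derivatives of $h$. We show that the resulting model $\cC$ satisfies (P2).

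Suppose $g$ fixes a smooth unmarked point $y\in\cC_b$ and is not the identity on the component $M$ through $y$. Let $c$ be the image of $y$ in $\cC_1$.

If $M$ is not contracted in $\cC_1$, the contraction is an isomorphism near $y$, and $c$ is an isolated fixed point in its fiber. By Step 2 a marked section passes through $y$, a contradiction.

If $c$ is a node or a marked point and $M$ belongs to the chain over $c$, then $g$ fixes the two points where the chain enters and leaves $M$. For a node this uses (P1) for $\cC_1$. So $g$ has three fixed points on $M\simeq\PP^1$, again a contradiction.

In the remaining case $M$ has a node $e$ such that the part $T$ of $\cC_b$ on the same side of $e$ as $M$ is a contracted tree, containing no marking of $\cC_1$. The element $g$ fixes $e$ and $y$. So it acts on $M$ as multiplication by a root of unity of some order $\ell>1$ prime to $p$, and all its orbits on $M\smallsetminus\{e,y\}$ have size $\ell$. Consequently
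\begin{equation}\label{Eq:divisible}
\text{every $G$-invariant divisor supported on the markings has degree divisible by $\ell$ on $T$.}
\end{equation}

The preimage of $T\smallsetminus\{e\}$ in $C^{\rm an}_\Omega$ is a closed disc $\mathbb D$. It contains no pole of $z$, so $z$ maps it finitely onto a closed disc $\mathbb D'$, and $\mathbb D$ is a connected component of $z^{-1}(\mathbb D')$. The degree of $\mathbb D\to\mathbb D'$ is therefore the inseparable degree of $z$ times the order of the stabilizer of $\mathbb D$ in $\Gamma$. This stabilizer acts freely, by the choice of $\Delta_0$. By Lemma \ref{Lem:disc}(1) the degree is a power of $p$.

By stability $T$ contains a marking, so $h$ has a zero in $\mathbb D'$. Affine changes of coordinate only rescale Hasse derivatives. So by Lemma \ref{Lem:disc}(2), the number of zeros of some $h^{[j]}(z)$ in $\mathbb D$ is a power of $p$. The divisor of zeros of this function is $G$-invariant and supported on the markings. This contradicts \eqref{Eq:divisible}.
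\end{proof}

\subsection{Existence of flagged models}
The induction below is that of de Jong \cite{dJ2}.

\begin{theorem}\label{Th:tower}
Let $S$ be a projective variety and $K_n=k(S)(z_1,\dots,z_n)$ a purely transcendental extension. Let $V$ be a projective variety with $k(V)$ finite over $K_n$, and let $V^\circ\subset V$ be a dense open. There are an alteration $S'\to S$ and a toroidal family $Y\to S'$ such that:
\begin{enumerate}
\item $L=k(Y)$ is finite and normal over $K_nk(S')$, and contains $k(V)$;
\item $\Aut(L/K_nk(S'))$ acts on $Y$, and the action is flagged;
\item $Y\dashrightarrow V$ is a morphism, carrying the interior into $V^\circ$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $n=0$ take $Y=S'$, as provided by \cite[Theorem 4.1]{dJ1}.

Let $n>0$. Choose finitely many nonzero $f_j\in k(V)$, including a system of homogeneous coordinates for $V$ and generators of the coordinate ring of an affine open in $V^\circ$. Apply Proposition \ref{Prop:prepare} with $E=K_{n-1}$, $z=z_n$, and $K$ the normal closure of $k(V)$ over $K_n$. Let $B^\circ\subset B$ be a dense open over which $\cC$ is smooth and the $f_j$ are units away from the markings.

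By induction applied to $(B,B^\circ)$ we obtain $Y_{n-1}\to S'$. Put $Y_n=\cC\times_BY_{n-1}$. Its function field $L=K\cdot k(Y_{n-1})$ is normal over $K_nk(S')$, and its automorphisms over this field act compatibly on both factors. By Lemma \ref{Lem:curve-step} the action is flagged.

The $f_j$ are units on the interior of $Y_n$, so they are monomials. Let $Y$ be the normalized blowing up of the product of the conjugates of the fractional ideal generated by the homogeneous coordinates. It maps to $V$, and its action is flagged by Lemma \ref{Lem:flagged}(4).
\end{proof}

\section{Separating the displacements}\label{Sec:good}

\subsection{Good points}
Fix a flagged action of $G$ on $Y\to S$, and put $N=|G|$. At a point $y$ write $\cR=R^{\perf}$. The $p$-power roots of monomials are also called monomials. Given a chart and a power $Q$ of $p$, put
\begin{equation}\label{Eq:weights}
w_j=x_j^{Q^{j-n}},\qquad v_{g,j}=gw_j/w_j-1=u_{g,j}^{Q^{j-n}}\in\cR\qquad(g\in P_y).
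\end{equation}

\begin{definition}\label{Def:good}
The point $y$ is \emph{good} if there are a chart satisfying (F2), a power $Q$ of $p$, a chain of subgroups $1=H_0\subsetneq\dots\subsetneq H_s=P_y$, indices $i_1,\dots,i_s$, and monomials $\nu_1,\dots,\nu_s\in\cR$, such that for each $l$ the following hold in $\cR$:
\begin{enumerate}
\item[(a)] $v_{g,i_l}$ divides $\nu_l$ for $g\in H_l\smallsetminus H_{l-1}$;
\item[(b)] $\nu_l^N$ divides $v_{g,j}$ for $g\in H_l$ and $j\ne i_l$;
\item[(c)] $\nu_l^N$ divides $v_{g,j}$ for $g\in H_{l-1}$ and all $j$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem:good-open}
The good points are the closed points of an open subset of $Y$. Any point of a refinement lying over a good point is good.
\end{lemma}

\begin{proof}
Conditions (a)--(c) pass to a subgroup of $P_y$: intersect the chain with it and omit repeated terms. This and Section \ref{Sec:refinements} give the second assertion.

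For the first, spread the chart and the finitely many divisibility relations out to a $G_y$-equivariant \'etale neighborhood and its perfection. Shrink it so that each of its points has the same stabilizer in $G_y$ as its image $y_1$ has in $G$. The $x_i$ form a chart at $y_1$ satisfying (F2), and $P_{y_1}\subset P_y$ by Lemma \ref{Lem:flagged}(2). So $y_1$ is good.
\end{proof}

\subsection{All points become good}
Call the action \emph{strict} if $Y$ is a toroidal embedding without self-intersection and each cone of its cone complex $\Sigma$ maps injectively to $\Sigma/G$. The barycentric subdivision is canonical and projective, and it makes the action strict; see \cite{AW} and \cite{Niziol}. Then $\Sigma/G$ is a cone complex, and its projective subdivisions give equivariant toroidal modifications with strict action. In particular, by \cite{KKMS}, we can also make $Y$ smooth with strict normal crossings boundary.

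\begin{proposition}\label{Prop:good}
There is an equivariant toroidal modification of $Y$ on which the action is strict and every point is good.
\end{proposition}

\begin{proof}
We may assume $Y$ smooth and the action strict. Then every monomial at a point is a local equation of a global divisor $E$ supported on the boundary. There are countably many such $E$. Blowing up the conjugates of the fractional ideals $\cO_Y+\cO_Y(E)$ in turn, we get a sequence of equivariant toroidal modifications
$$Y\leftarrow Y_1\leftarrow Y_2\leftarrow\cdots.$$

Suppose that every $Y_\alpha$ has a point which is not good. By Lemma \ref{Lem:good-open} these points define closed subsets which map to one another. By properness their images in a fixed $Y_\alpha$ are closed, so they stabilize. Hence there is a compatible sequence of points $y_\alpha$ which are not good. We derive a contradiction.

Use a chart satisfying (F2) and (F3) at the image of the $y_\alpha$ in $Y$. The groups $P_{y_\alpha}$ decrease, so we may assume they all equal one group $P$. Let $R_\alpha=\cO^h_{Y_\alpha,y_\alpha}$ and $\cO=\bigcup R_\alpha$. This is a local domain in which any two monomials are comparable for divisibility.

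\emph{Monomial primes.} Let $m\in\cO$ be a non-unit monomial. By comparability, the monomials of $R_\alpha$ having a power in $m\cO$ form a prime ideal of the monoid. They generate the ideal $\fp_\alpha\subset R_\alpha$ of the closure of a stratum, and
$$\fp=\sqrt{m\cO}=\bigcup\fp_\alpha.$$
Call these ideals $\fp$, and the zero ideal, \emph{monomial primes}. They are $P$-stable and totally ordered by inclusion. For $\fp=\sqrt{m\cO}$ put $\fp^-=\bigcap_em^e\cO$. This ideal is $P$-stable, contains every monomial prime strictly smaller than $\fp$, and contains no monomial with radical $\fp$.

\emph{Claim. Let $\fp$ be a monomial prime containing $u_{g,1},\dots,u_{g,i-1}$ but not $u_{g,i}$. Then $u_{g,i}$ is a monomial in $\cO$.}

Indeed, for large $\alpha$ the first $i-1$ displacements lie in $\fp_\alpha$. By (F3), $u_{g,i}$ then has no zero on the open stratum of $\Spec R_\alpha/\fp_\alpha$. So $u_{g,i}\equiv m'$ modulo $\fp$ for a monomial $m'\notin\fp$. By comparability $\fp=m'\fp$, so $u_{g,i}\in m'(1+\fp)$. This proves the claim.

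By induction on $i$, the ideal $\fp_{g,i}=\sqrt{(u_{g,1},\dots,u_{g,i})}$ is a monomial prime. For $g\ne1$ the prime $\fp_g=\fp_{g,n}$ is nonzero. Let $i(g)$ be the least $i$ with $\fp_{g,i}=\fp_g$. Then
\begin{equation}\label{Eq:type}
\begin{gathered}
u_{g,j}\in\fp_g^-\ \text{ for }j<i(g),\qquad u_{g,j}\in\fp_g\ \text{ for all }j,\\
u_{g,i(g)}\ \text{ is a monomial with radical }\fp_g.
\end{gathered}
\end{equation}

\emph{The chain.} List the distinct pairs $(\fp_g,i(g))$ as $(\fp_1,i_1),\dots,(\fp_s,i_s)$, ordered by increasing prime and, for equal primes, by decreasing index. Let $H_l$ consist of $1$ and the elements whose pair is among the first $l$. By \eqref{Eq:type},
$$H_l=\{g\in P\ :\ u_{g,j}\in\fp_l^-\text{ for }j<i_l,\ \text{ and }u_{g,j}\in\fp_l\text{ for all }j\}.$$
This is a subgroup, since $g\mapsto 1+u_{g,j}$ is a cocycle and both ideals are $P$-stable.

Let $m_l$ be the product of the $u_{g,i_l}$ over $g\in H_l\smallsetminus H_{l-1}$. It is a monomial with radical $\fp_l$. Put $\nu_l=m_l^{Q^{i_l-n}}$, so that (a) holds. Conditions (b) and (c) ask that
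$$m_l^N\quad\text{divide}\quad u_{g,j}^{Q^{j-i_l}}$$
for certain $g\in H_l$ and $j$. In each instance with $j\le i_l$ we have $u_{g,j}\in\fp_l^-$, and this holds for every $Q$. In each instance with $j>i_l$ we have $u_{g,j}\in\fp_l$, and it holds for $Q$ large.

Fix such a $Q$. These finitely many divisibility relations in $\cO^{\perf}$ already hold in some $R_\alpha^{\perf}$. So $y_\alpha$ is good, a contradiction.
\end{proof}

\section{The quotient at a good point}\label{Sec:quotient}

Fix a good point $y$ with the data of Definition \ref{Def:good}, and write $P=P_y$. We also write $\fn$ for the prime over $\fn$ in any ring between $R$ and $\cR$.

\subsection{A partial Frobenius cover}
Let $\tilde S\to S$ be the Frobenius cover with function field $k(S)^{1/Q^n}$. Put
$$\tilde F=F\big(k(\tilde S),w_1,\dots,w_n\big),$$
and let $\tilde R=\cR\cap\tilde F$ be the normalization of $R$ in $\tilde F$. It is the henselization of the toric scheme over $\tilde S$ with the same cone $\sigma$ and with coordinates $w_j$.

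The field $\tilde F$ is stable under $G_y$. To see this, let $F_i$ be the separable closure of $k(S)(x_1,\dots,x_i)$ in $F$, which is $G_y$-stable by (F2). For a power $q$ of $p$ we have
$$F_i^{1/q}=F_i\big(k(S)^{1/q},x_1^{1/q},\dots,x_i^{1/q}\big).$$
So $\tilde F$ is the compositum of the fields $F_i^{1/Q^{n-i}}$ for $0\le i\le n$.

\subsection{Invariant coordinates}

\begin{lemma}\label{Lem:coordinates}
There are powers $d_1,\dots,d_n$ of $p$ with $\prod d_j=|P|$, and $P$-invariant elements $\xi_1,\dots,\xi_n\in\tilde F$ with $\xi_j\in w_j^{d_j}(1+\fn)$.
\end{lemma}

\begin{proof}
Define $P$-stable ideals of $\cR$ by $\fa_l=\nu_{l+1}^N\cR$ for $l<s$, and $\fa_s=\fn$. By (c), or by the definition of $P$ when $l=s$, we have $v_{g,j}\in\fa_l$ for all $g\in H_l$. So by (a),
\begin{equation}\label{Eq:ideals}
\fa_{l-1}\subset\nu_l\cR\subset\fa_l.
\end{equation}
We construct, by induction on $l$, elements $\xi_j\in\tilde F$ which are $H_l$-invariant and satisfy
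$$\xi_j\in w_j^{d_j}(1+\fa_l),\qquad\prod d_j=|H_l|.$$
For $l=0$ take $\xi_j=w_j$.

Suppose the $\xi_j$ are constructed for $l-1$. Write $i=i_l$, $\nu=\nu_l$ and $m=[H_l:H_{l-1}]$. Since the $d_j$ are powers of $p$, for $g\in H_l$ we have
$$g\xi_j/\xi_j-1\ \equiv\ v_{g,j}^{d_j}\pmod{\nu^N}.$$
For $j\ne i$ the left side therefore lies in $\nu^N\cR$, by (b). For $j=i$ and $g\notin H_{l-1}$ it is a unit multiple of $v_{g,i}^{d_i}$, by (a) and the inequality $d_i<N$. In particular it divides $\nu^{d_i}$.

Let $g,h$ run over the cosets $H_l/H_{l-1}$, and put
$$e_g=\prod_{h\ne g}\frac{h\xi_i}{h\xi_i-g\xi_i}.$$
These are the values at $0$ of the Lagrange polynomials for the distinct points $g\xi_i$. So $\sum e_g=1$, and $\gamma e_g=e_{\gamma g}$ for $\gamma\in H_l$. The inverse of the factor indexed by $h$ is $-h\big((h^{-1}g\xi_i)/\xi_i-1\big)$, which divides $\nu^{d_i}$. Since $d_i(m-1)<|H_l|\le N$, we get $e_g\in\nu^{1-N}\cR$.

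Now define
$$\xi_i'=\prod_gg\xi_i,\qquad\qquad \xi_j'=\sum_ge_g\cdot g\xi_j\quad(j\ne i).$$
These are $H_l$-invariant elements of $\tilde F$. We have $\xi_i'\in\xi_i^m(1+\fa_l)$, and for $j\ne i$,
$$\xi_j'/\xi_j-1=\sum_ge_g\,(g\xi_j/\xi_j-1)\ \in\ \nu\cR.$$
By \eqref{Eq:ideals} the $\xi_j'$ have the required form, with $d_i$ replaced by $md_i$.
\end{proof}

\subsection{The quotient is toric up to Frobenius}
Let
$$\Lambda_y=\{b\in\ZZ^n\ :\ \chi(g)^b=1\text{ for all }g\in G_y\}.$$
Let $V_{\sigma,\Lambda_y}=V_\sigma/A_y$ be the scheme defined like $V_\sigma$, with the lattice $\ZZ^r\oplus\Lambda_y$ in place of $\ZZ^{r+n}$.

\begin{theorem}\label{Th:quotient}
Let $y$ be a good point whose cone $\sigma$ is simplicial. Then $(R^{G_y})^{\perf}$ is isomorphic, over $S$ and compatibly with boundaries, to the perfection of the henselization of $V_{\sigma,\Lambda_y}$ at a point of its closed stratum.
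\end{theorem}

\begin{proof}
Take $\xi_j$ as in Lemma \ref{Lem:coordinates} and put $q_j=d_jQ^{j-n}$, an integral power of $p$. For $g\in G_y$ we have $g\xi_j/\xi_j\equiv\chi_j(g)^{q_j}$ modulo $\fn$. Averaging over $G_y/P$, whose order is prime to $p$, we may assume that
\begin{equation}\label{Eq:eigen}
g\xi_j=\chi_j(g)^{q_j}\,\xi_j\qquad(g\in G_y).
\end{equation}

Let $B\subset\tilde R$ be the henselization, at the image of $y$, of the toric scheme over $\tilde S$ with cone $\sigma$ and coordinates $w_j^{d_j}$. The inclusion $\phi_0\colon B\to\tilde R$ is finite, purely inseparable, of degree $\prod d_j=|P|$. The substitution $w_j^{d_j}\mapsto\xi_j$ defines a second local homomorphism $\phi\colon B\to\tilde R$ over $\tilde S$. The two agree modulo $\fn$, and on each monomial they differ by a unit.

We show that $\phi$ is also finite of degree $|P|$. As $\sigma$ is simplicial, there are monomials $m_1,\dots,m_c\in B$, with $c=\dim\sigma$, whose common zero set is the closed stratum. Complete them to a system of parameters $(m,z)$ of $B$. For $\psi=\phi_0$ or $\phi$, the images $\psi(m,z)$ form a system of parameters of $\tilde R$. So $\psi$ is finite, the rings being henselizations of schemes of finite type, and it is injective for dimension reasons. The extension and associativity formulas for multiplicities give
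$$\deg(\psi)\cdot e\big((m,z);B\big)\ =\ e\big(\psi(m,z);\tilde R\big)\ =\ e\big(\psi(m);\tilde R_\fn\big)\cdot e\big(\psi(z);\tilde R/\fn\big).$$
The right side is the same for $\phi_0$ and $\phi$. Hence $\deg\phi=|P|$.

The group $P$ acts faithfully on $\tilde R$ and fixes $\phi(B)$ pointwise. So $\phi(B)\subset\tilde R^P$ is a finite birational extension. Since $B$ is normal, $\phi(B)=\tilde R^P$.

Now pass to perfections. We find that the substitution $x_j\mapsto\eta_j=\xi_j^{1/q_j}$ identifies the perfected henselization of $V_\sigma$ with $(R^P)^{\perf}$. Each $\eta_j$ is a unit multiple of $x_j$, so the boundaries correspond. By \eqref{Eq:eigen} we have $g\eta_j=\chi_j(g)\eta_j$. Taking invariants under $G_y/P=A_y$ gives the theorem.
\end{proof}

\section{Semistability}\label{Sec:semistable}

\subsection{The cone complex of the quotient}
Assume the action on $Y$ is flagged and strict. For a cone $\sigma\in\Sigma$ and a point $y$ of its stratum, define a lattice
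$$N'_\sigma=\RR\sigma\cap(\ZZ^r\oplus\Lambda_y^\vee).$$
Its dual is the group of germs at $y$ of Cartier divisors supported on the boundary for which $G_y$ acts trivially on the fiber of the associated line bundle. So it is independent of the chart. By (F1) and Lemma \ref{Lem:flagged}(3) it is also independent of $y$.

\begin{lemma}\label{Lem:lattice}
The lattices $N'_\sigma$ make $\Sigma/G$ a cone complex with integral structure, mapping to the cone complex $\Sigma_S$ of $(S,D)$. On a refinement $Y'\to S'$, the corresponding lattices are those induced from $(\Sigma/G,N')\times_{\Sigma_S}\Sigma_{S'}$.
\end{lemma}

\begin{proof}
For a cone $\tau$, let $T_\tau$ be the subtorus on which the characters in $\tau^\perp$ are trivial. Regard $A_y$ as a subgroup of the torus, with trivial $t$-coordinates.

Let $\tau$ be a face of $\sigma$, and let $y_1$ be a nearby point of its stratum. We claim that $A_{y_1}=A_y\cap T_\tau$. An element of $G_{y_1}$ fixes the closure of that stratum pointwise, and $gx_i/x_i$ is constant there. This gives one inclusion. Conversely, an element of $A_y\cap T_\tau$ lifts to some $g\in G_y$ of order prime to $p$. By Lemma \ref{Lem:flagged}(2), $g$ acts through the torus in a suitable chart, so it fixes the stratum of $\tau$ pointwise.

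Taking annihilators gives $\ZZ^r\oplus\Lambda_{y_1}=(\ZZ^r\oplus\Lambda_y)+\tau^\perp$. Hence $N'_\tau=\RR\tau\cap N'_\sigma$, which proves the first assertion.

For the second, $G_y$ acts on the fiber of $Y'$ over $y$ through $\chi$. So a point $y'$ of that fiber with cone $\sigma'$ has $A_{y'}=A_y\cap T_{\sigma'}$. As before, $N'_{\sigma'}=\RR\sigma'\cap(\ZZ^{r'}\oplus\Lambda_y^\vee)$, which is the induced lattice.
\end{proof}

\subsection{Subdivisions}
A map of cone complexes with integral structure is \emph{semistable} if both complexes are regular and the primitive generator of each ray maps either to zero or to the primitive generator of a ray. We use the following theorem, conjectured in \cite{AK}.

\begin{theorem}[Adiprasito--Liu--Temkin \cite{ALT}]\label{Th:ALT}
Let $f\colon\Xi\to\Theta$ be a surjective map of finite cone complexes with integral structure, with $f^{-1}(0)=\{0\}$. There are a complex $\Theta_1$, obtained from $\Theta$ by a projective subdivision and by passing to sublattices of finite index, and a projective subdivision $\Xi_1$ of $\Xi\times_\Theta\Theta_1$, such that $\Xi_1\to\Theta_1$ is semistable.
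\end{theorem}

The condition on $f^{-1}(0)$ can be dropped. First subdivide $\Xi$ to make it regular. Then apply the theorem to the subcomplex spanned by the rays with nonzero image, and take joins with the remaining faces.

In characteristic $p$ we avoid realizing $\Theta_1$ by a smooth cover of the base, using instead the next lemma.

\begin{lemma}\label{Lem:base-change}
Let $\Xi_1\to\Theta_1$ be semistable, and let $\Theta'\to\Theta_1$ be a map from a regular complex. Then $\Xi_1\times_{\Theta_1}\Theta'$ has a projective subdivision which is semistable over $\Theta'$.
\end{lemma}

\begin{proof}
Each ray of a regular complex has a coordinate function, which is linear on every cone. The $i$-th coordinate function of $\Theta_1$ pulls back to a sum $a_{i1}+a_{i2}+\cdots$ of distinct coordinate functions of $\Xi_1$. It also pulls back to a sum $b_{i1}+b_{i2}+\cdots$ of coordinate functions of $\Theta'$, possibly with repetitions. Let $A_{ij}$ and $B_{ic}$ be the partial sums.

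Subdivide the fiber product by the signs of all $A_{ij}-B_{ic}$. The functions
$$o_{ijc}=\min\big(b_{ic},\ \max(0,\ A_{ij}-B_{i,c-1})\big)$$
are now linear on each cone. Subdivide again by the signs of the differences $o_{ijc}-o_{i'j'c'}$ for which $b_{ic}=b_{i'c'}$. Both subdivisions are projective.

Consider a cone of the fiber product, and a cone of maximal dimension in its subdivision. Take the distinct $A_{ij}$ which are not identically $0$ or the full sum there. Each lies in one interval $[B_{i,c-1},B_{ic}]$ and equals $B_{i,c-1}+o_{ijc}$. These $o_{ijc}$, the nonzero coordinates $b$ of $\Theta'$, and the coordinates of the rays over $0$ form a lattice basis. In this basis the cone is defined by the nonnegativity of the last group of coordinates, and by one chain
$$0\le o\le o'\le\dots\le b$$
for each $b$. The successive differences in each chain add up to $b$. So the cone and its faces are semistable over $\Theta'$.
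\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Th:main}]
Choose a transcendence basis $z_1,\dots,z_n$ of $k(X)$ over $k(S)$. Apply Theorem \ref{Th:tower} with $V=X$ and $V^\circ=X\smallsetminus Z$, and replace $S$ by the resulting alteration and $X$ by its reduced main component. We obtain a toroidal family $Y\to S$ and a morphism $Y\to X$, such that the preimage of $Z$ lies in the boundary. The extension $k(Y)/k(X)$ is normal, and its automorphism group $G$ has a flagged action on $Y$. By Proposition \ref{Prop:good} we may assume that the action is strict and that every point is good.

The map $(\Sigma/G,N')\to\Sigma_S$ of Lemma \ref{Lem:lattice} is surjective, since $Y\to S$ is proper and surjective. Theorem \ref{Th:ALT} gives a semistable map $\Xi_1\to\Theta_1$. Let $S_1\to S$ be the toroidal modification given by the subdivision underlying $\Theta_1$, and let $c$ be a multiple of all the lattice indices.

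Choose finitely many rational functions on $S_1$ which, near each point, include local equations for generators of the group of boundary Cartier divisors. Adjoin their $c$-th roots, and apply \cite[Theorem 4.1]{dJ1} to the normalization of $S_1$ in the resulting field. We obtain an alteration $(S',D')$ for which $\Sigma_{S'}\to\Sigma_S$ factors through $\Theta_1$, integral structures included.

By Lemma \ref{Lem:base-change}, the complex $(\Sigma/G,N')\times_{\Sigma_S}\Sigma_{S'}$ has a projective subdivision which is semistable over $\Sigma_{S'}$. Let $Y'\to S'$ be the corresponding refinement. Its points are good by Lemma \ref{Lem:good-open}, and its cones are simplicial. By Theorem \ref{Th:quotient}, the perfected henselization of $Y'/G$ at the image of any $y'$ is that of $V_{\sigma',\Lambda_{y'}}$ at a point.

By Lemma \ref{Lem:lattice}, the cone $\sigma'$ is regular for the lattice $\ZZ^{r'}\oplus\Lambda_{y'}^\vee$, and each of its generators maps to a standard basis vector of $\ZZ^{r'}$ or to $0$. Every standard basis vector occurs, since each $t'_i$ vanishes at $y'$. So the generators of $\sigma'$ can be completed to a lattice basis by vectors mapping to $0$. This exhibits $V_{\sigma',\Lambda_{y'}}$ as an open subset of a standard semistable scheme. Thus $Y'/G\to S'$, with the image of the boundary, is semistable up to Frobenius.

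Finally, $k(Y')^G$ is purely inseparable over $K'=k(X)k(S')$. Let $X'$ have the same underlying space as $Y'/G$, with structure sheaf $\cO_{Y'/G}\cap K'$. It is finite over a Frobenius twist of $Y'/G$. So it is a normal projective model of $K'$ with the same perfection as $Y'/G$. The morphism $Y'\to X\times_SS'$ factors through it, and we let $Z'$ be the image of the boundary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:valuation}]
The ring $\cO$ contains $k=\bar\FF_p$. A flat scheme of finite type over $\cO$ is finitely presented. So $\cX$ descends to a flat projective family, with geometrically integral generic fiber, over a finitely generated $k$-subalgebra of $\cO$. Compactify it to $X\to S$ and apply Theorem \ref{Th:main}.

The dominant morphism $\Spec\cO\to S$ lifts to $S'$, since $S'\to S$ is an alteration and the fraction field of $\cO$ is algebraically closed. Let $\cX'$ be the reduction of the pullback of $X'$. The local isomorphisms of perfections spread out to an \'etale cover of $X'$ and pull back to $\cX'$. The $t_i$ become nonzero elements $a_i\in\cO$, which gives the stated local form. In particular the generic fiber is dense in $\cX'$, and $\cX'\to\cX$ is birational.
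\end{proof}

\section{Further comments}

\subsection{Simultaneous models}
A point which is good for $G$ is good for every subgroup $H$. So on the variety $Y'$ above, Theorem \ref{Th:quotient} shows that all the quotients $Y'/H$ are toroidal over $S'$ up to Frobenius. The maps between them are \'etale on the interiors, because $G$ acts freely there by Lemma \ref{Lem:flagged}(3).

In Theorem \ref{Th:tower} we may take for $V$ any alteration of $X$. Thus any given finite extension of $k(X)$ can be made toroidal up to Frobenius simultaneously with $k(X)$, by normalizing the same model $X'$.

\subsection{Equivariance}
Suppose a finite group acts on $X$ over $S$. Choose the $z_i$ invariant, and let $G_1\supset G$ be the group of automorphisms of $k(Y)$ over $k(S')(z_1,\dots,z_n)$ which preserve $K'$. Its action is flagged. It normalizes $G$, so it preserves the lattices $N'_\sigma$. Applying Proposition \ref{Prop:good} to $G_1$, and subdividing $(\Sigma/G_1,N')$, we obtain an equivariant $X'$.

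\subsection{Note on gluing}
At each point the proof yields an honest toric ring, namely $\tilde R^{G_y}$. Its function field depends on the exponent $Q$, and the proof of Proposition \ref{Prop:good} requires different exponents at different points; compare Section \ref{Sec:example}. For a fixed $Q$, the displacements of two coordinates can have comparable size along part of the boundary, and there Lemma \ref{Lem:coordinates} does not apply. To obtain a smooth purely inseparable alteration by this method, one would have to resolve the quotient along these loci.

\end{document}
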